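\documentclass[10pt]{article}
\usepackage[english]{babel}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{indentfirst}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\N}{\mathrm N}
\newcommand{\qr}[2]{\left(\frac{#1}{#2}\right)_4}
\newcommand{\dd}{\,\mathrm d}

\title{Zero-free half-planes for all Hecke $L$-functions of $\mathbb Q(i)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Taking as input the recently proved Riemann hypothesis for Hecke characters
of finite order, we show that the $L$-function of every unitary Hecke
character of $\mathbb Q(i)$, of any infinity type, is zero-free in
$\Re s>11/12$. This follows from a theorem that turns zero-density bounds
for quartic twists in $1/2<\Re s\le3/4$ into zero-free half-planes. The
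density hypothesis would give $\Re s>13/16$, and a single zero to the right
of $3/4$ forces polynomially many twists of some character to violate the
Riemann hypothesis. The proof uses the quartic Kubota series to relate two
first moments of reciprocal $L$-functions, only one of which has a main term.
\end{abstract}

\section{Introduction}

The purpose of this paper is to carry the quartic proof of the
Quasi-Riemann Hypothesis over to Hecke characters of infinite order, with a
much wider half-plane.

OpenAI obtained the boundaries $7/8$ and $11/12$ for the finite-order
characters of $\mathbb Q(\sqrt{-3})$ \cite{qrh,qrh-alt}. Liu obtained
$0.87488\ldots$ for those of any number field \cite{liu}, and further
refinements appear in \cite{cw}. Ji used quartic Gauss sums to show that
$\zeta_{\mathbb Q(i)}(s)\ne0$ for $\Re s>599/600$ \cite{ji}. Since then the
Riemann hypothesis has been established by other methods, first for
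Dirichlet $L$-functions (see \cite{banks}) and then for Dedekind
$\zeta$-functions (see \cite{erh} and its references). Applied to ray class
fields, the latter result gives the following statement.
\begin{quote}
(F) The $L$-functions of the finite-order Hecke characters of
$\mathbb Q(i)$ have no zeros in $\Re s>1/2$.
\end{quote}
We quote (F) from these recent preprints, and all our theorems depend on it.

Statement (F) does not cover characters of infinite order, such as Hecke's
angular characters or the characters of the elliptic curves $y^2=x^3-Dx$.
According to Sono \cite{sono}, a zero-free half-plane for infinity type
$\pm1$ over $\mathbb Q(\sqrt{-3})$ has been claimed by Rubinstein and
Restrepo Borrero. We treat every infinity type over $\mathbb Q(i)$. From now
on a Hecke character means a unitary Hecke character of $\mathbb Q(i)$.

\begin{theorem}\label{thm:main}
For every Hecke character $\eta$, the function $L(s,\eta)$ has no zeros in
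$\Re s>11/12$.
\end{theorem}

Write $\chi_u=\qr{u}{\cdot}$. Let $N_\eta(\sigma,U,T)$ count the
fourth-power-free $u\in\mathbb Z[i]$ with $|u|^2\le U$ such that
$L(s,\eta\chi_u)$ has a zero in $\Re s\ge\sigma$, $|\Im s|\le T$. Call a
continuous function $E$ on $[1/2,3/4]$ \emph{admissible} if, for every
$\eta$, every $\sigma\in(1/2,3/4]$ and every $\varepsilon>0$, there is an
$A$ with
\begin{equation}\label{eq:admissible}
N_\eta(\sigma,U,T)\ll_{\eta,\sigma,\varepsilon}U^{E(\sigma)+\varepsilon}T^A
\qquad(U,T\ge1).
\end{equation}

\begin{theorem}\label{thm:transfer}
\textup{(i)} Let $3/4\le\theta<1$. If $\frac14+3(\theta-\sigma)$ is
admissible, then no $L(s,\eta)$ vanishes in $\Re s>\theta$.

\textup{(ii)} If the density hypothesis exponent $2(1-\sigma)$ is
admissible, then no $L(s,\eta)$ vanishes in $\Re s>13/16$.
\end{theorem}

Taking $\theta$ slightly larger than $3/4$ in (i) shows that a zero beyond
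$3/4$ cannot be an isolated failure of the Riemann hypothesis.

\begin{corollary}
If some Hecke $L$-function of $\mathbb Q(i)$ has a zero in $\Re s>3/4$, then
there are $\eta$, $\sigma\in(1/2,3/4]$ and $\delta>0$ such that
$N_\eta(\sigma,U,T)$ is not $O(U^{5/2-3\sigma+\delta}T^A)$ for any $A$.
\end{corollary}

These results fall short of the Riemann hypothesis for characters of
infinite order. We can verify the hypothesis of
Theorem~\ref{thm:transfer}(i) only for $\theta\ge11/12$, and we do not prove
the hypothesis of (ii).

The isolation of a reciprocal $L$-function as a main term, and the argument
by contradiction with a supremum of zeros, come from \cite{qrh}. The quartic
coefficients, the two Poisson summations around one reflection, and the
grouping of twists by their zeros follow \cite{ji}. The gain comes from
three changes.

1. In \cite{ji} the second Poisson sum is bounded term by term. We identify
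it as another first moment of reciprocal $L$-functions, for a different
infinity type, and estimate it in the same way as the first. This lets us
work near the fixed point of the reflection.

2. The reflection sends infinity type $\ell$ to $2\ell+1$, so we treat all
Hecke characters at once.

3. The quotient of two quartic twists of $\eta$ has finite order. Hence (F)
makes the method of Hal\'asz and Tur\'an \cite{ht} available, and few twists
can have zeros to the right of $3/4$.

\section{Notation and main propositions}

\subsection{Arithmetic notation}

Put $\lambda=1+i$, $\N a=|a|^2$, $\alpha(a)=a/|a|$ and
$e(x)=\exp(2\pi i\Re x)$. A Gaussian integer is primary if it is
$1\bmod\lambda^3$. We identify odd ideals with their primary generators.

Let $S$ be a finite set of Gaussian primes that contains $\lambda$ and all
primes of norm below a large absolute constant. The letters $b,c,f,p$ denote
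primary Gaussian integers coprime to $S$, and $b,p$ are always prime. The
subscript in $L_S$ and $\zeta_S$ means that the Euler factors at $S$ are
removed from $L$ and $\zeta_{\mathbb Q(i)}$.

Up to a factor $\N c^{it}$, which only translates the zeros and which we
omit, a Hecke character unramified outside $S$ has the form
$\eta(c)=\alpha(c)^\ell\xi(c)$. Here $\ell\in\mathbb Z$, and $\xi$ is a
character of the primary residue classes to a modulus composed of primes in
$S$. We call $\ell$ the \emph{frequency} of $\eta$. Let $\Theta\le1$ be the
supremum of the real parts of the zeros of all Hecke $L$-functions of
$\mathbb Q(i)$.

Define
\[
g(r,c)=\sum_{x\bmod c}\qr{x}{c}e(rx/c),\qquad
G(r,c)=\overline{g(r^3,c)}/|c|,
\]
and, as in \cite{ji},
\begin{equation}\label{eq:F}
F_c(u)=\frac{\alpha(c)}{|c|}\qr{-1}{c}\sum_{r\bmod c}G(r,c)e(-ru/c).
\end{equation}
For a Hecke character $\omega$ unramified outside $S$ and for $\nu$ coprime
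to $S$, the Kubota series is
\[
Z(s,\nu,\omega)=L_S(4s-1,\omega^4)\sum_c
\frac{\omega(c)\overline{g(\nu,c)}}{\N c^{s+1/2}}\qquad(\Re s>1).
\]

For a function $\varphi$ modulo $q$, put
$\varphi^\vee(u)=\sum_{r\bmod q}\varphi(r)e(-ru/q)$. Fix a nonnegative,
nonzero $V\in C_c^\infty((1,2))$, with Mellin transform $\widehat V$.
Implied constants may depend on $\varepsilon$ and on all fixed characters,
moduli, weights and exponents.

\subsection{The smoothed sums}

A \emph{datum} $\mathfrak d=(\omega,\varphi,q,j,\kappa,\Psi)$ consists of
the following objects:
\begin{itemize}
\item a Hecke character $\omega$ unramified outside $S$;
\item a modulus $q$ composed of primes in $S$, and a function $\varphi$
modulo $q$ supported on elements coprime to $S$;
\item integers $j$ and $\kappa$;
\item a function $\Psi$, holomorphic in $\Re s>1/2$ and rapidly decreasing
in the closed vertical strips there.
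\end{itemize}

Only finitely many data occur for a given $\eta$. We fix a modulus $m$,
composed of primes in $S$, that is divisible by $16q$ for each of them. Put
\[
y_b=\mathbf 1_{b\equiv1\ (m)}\,(\log\N b)\,V(\N b/Y)\,\frac{|b|}{g(1,b)}.
\]
For $X,H,Y\ge1$ the smoothed sum attached to $\mathfrak d$ is
\begin{equation}\label{eq:T}
\begin{aligned}
\mathcal T_{\mathfrak d}(X)={}&\frac1{\sqrt{HY}}\sum_by_b
\sum_{r\in\mathbb Z[i]}\varphi(r)\alpha(r)^j\qr{r}{b}V\Bigl(\frac{\N r}H\Bigr)\\
&\times\frac1{2\pi i}\int_{(4)}\Psi(s)
\Bigl(\frac{\N r}H\Bigr)^{\kappa(s-1/2)}X^{s-1/2}Z(s,r^3,\omega)\dd s.
\end{aligned}
\end{equation}

Now let $\eta$ have frequency $\ell\ge1$, and enlarge $S$ so that $\eta$ is
unramified outside $S$. Let $q_1$ be the product of the odd primes in $S$,
and put $q=4q_1$. Let $J(u)$ equal $\qr{u}{q_1}$ if $u\equiv1\pmod4$, equal
$-\qr{u}{q_1}$ if $u\equiv1+\lambda^3\pmod4$, and vanish otherwise. Then $J$
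is multiplicative on primary elements and $J(f^4)=1$.

Define $\varphi$ by $\varphi^\vee=J$. It is supported on elements coprime to
$S$. At an odd prime this holds because the residue symbol is nontrivial,
and at $\lambda$ it holds because $e(r/\lambda)=1$ when $\lambda\mid r$. Put
\begin{equation}\label{eq:omega}
\omega(c)=\eta(c)\alpha(c)J(c)\qr{-q}{c},\qquad
\mathfrak d_0=(\omega,\varphi,q,0,0,e^{s^2}).
\end{equation}
We write $I=\mathcal T_{\mathfrak d_0}(X)$.

\subsection{Mellin transform of the main term}

For a datum $\mathfrak d$, with $s=z+w-1/2$, set
\begin{equation}\label{eq:Phi}
\begin{gathered}
\Phi_{\mathfrak d}(z,w)=\alpha(q)^j\,\N q^{w-1}\Psi(s)L_S(4s-1,\omega^4)\,
\gamma_j(w)\,\widehat V\bigl(1-w+\kappa(s-\tfrac12)\bigr),\\
\gamma_j(w)=i^{|j|}\pi^{1-2w}\frac{\Gamma(w+|j|/2)}{\Gamma(1-w+|j|/2)}.
\end{gathered}
\end{equation}
This function is holomorphic for $\Re w>0$, $\Re(z+w)>1$. It decreases
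rapidly in $(\Im z,\Im w)$, locally uniformly in the real parts.

For large $\Re z$ and $\Re w$, define $\mathcal Q$ by
\begin{equation}\label{eq:Q}
\sum_{f,c}\frac{\eta(c)F_c(f^4)}{\N c^z\,\N f^{4w}}
=\frac{\zeta_S(4w)}{L_S(z,\eta)}\,\mathcal Q(z,w).
\end{equation}
Lemma~\ref{lem:Q} continues $\mathcal Q$ to $\Re z>3/4$, $\Re w\ge1/8$. Let
$h_m$ be the number of invertible primary classes modulo $m$, and put
$U=XY/H$. The principal contribution to $I$ is
\begin{equation}\label{eq:Ipr}
I_{\rm pr}=\frac{Y^{1/2}}{h_m(2\pi i)^2}\int_{(5/2)}\int_{(2)}
\Phi_{\mathfrak d_0}(z,w)\widehat V(w+\tfrac12)X^{z-1/2}U^{w-1/2}
\frac{\zeta_S(4w)\mathcal Q(z,w)}{L_S(z,\eta)}\dd w\dd z.
\end{equation}
Its main term involves
\begin{equation}\label{eq:M}
M_\eta(X)=\frac1{2\pi i}\int_{(2)}e^{(z-1/4)^2}
\frac{L_S(4z-2,\omega^4)\,\mathcal Q(z,1/4)}{L_S(z,\eta)}X^z\dd z.
\end{equation}

\subsection{Three propositions}

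\begin{proposition}[Reflection of the smoothed sum]\label{prop:reflect}
There are finitely many data $\mathfrak d_1,\dots,\mathfrak d_n$,
independent of $X,H,Y$ and $m$, such that
\[
I=\sum_{i=1}^n\mathcal T_{\mathfrak d_i}(H^3/X).
\]
Each has $j=3(\ell+1)$ and a character of frequency $-(\ell+1)$.
\end{proposition}

In the next two propositions, $H$, $Y$ and $U=XY/H$ are fixed positive
powers of $X$.

\begin{proposition}[Estimate of the nonprincipal contribution]\label{prop:np}
Let $E$ be admissible with $E(\sigma)\ge5/2-3\sigma$, and put
\[
\mathcal N(X,U)=\max_{1/2\le\sigma\le3/4}U^{E(\sigma)-1/2}X^{\sigma-1/2}.
\]
Then
\begin{align}
I-I_{\rm pr}&\ll X^\varepsilon\bigl(\mathcal N(X,U)+U^{-1/4}X^{\Theta-1/2}\bigr),
\label{eq:np1}\\
\mathcal T_{\mathfrak d_i}(X)&\ll X^\varepsilon
\bigl(\mathcal N(XY,U)+U^{-1/4}(XY)^{\Theta-1/2}\bigr)\qquad(1\le i\le n).
\label{eq:np2}
\end{align}
\end{proposition}

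\begin{proposition}[Estimate of the main term]\label{prop:pr}
Suppose that $\Theta>3/4$, and put $\delta_0=\min(1/8,\Theta-3/4)$. There is
a constant $K\ne0$ such that
\[
I_{\rm pr}=U^{-1/4}Y^{1/2}X^{-1/2}
\bigl(KM_\eta(X)+O(X^{\Theta+\varepsilon}U^{-\delta_0})\bigr).
\]
\end{proposition}

\subsection{Outline of the proof}

Poisson summation in $r$ turns each sum \eqref{eq:T} into an average of
M\"obius sums of length $X$, twisted by $\chi_u$ with $\N u$ up to about
$U$. In $I$, the sum over $b$ is large when $u$ is a fourth power, and this
produces $M_\eta$. In the reflected sums, $b$ carries a nonzero frequency,
so no such term arises. The remaining terms on both sides are controlled by
the density of zeros. If they are small enough, then
$M_\eta(X)\ll X^{\Theta-\delta}$ with $\delta>0$ independent of $\eta$,
which contradicts the definition of $\Theta$.

\section{Reflection and Poisson summation}

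\subsection{Local estimates for quartic coefficients}

The next lemma is essentially contained in \cite[Section~3.1]{ji}.

\begin{lemma}\label{lem:F}
The coefficient $F_c(u)$ is multiplicative in $c$, and
$F_c(tu)=\qr{t}{c}F_c(u)$ if $(t,c)=1$. We have $F_p(u)=-\chi_u(p)$. For
$k\ge1$, the function $F_{p^k}$ vanishes unless $k\equiv1\pmod3$ or
$4\mid k$. With $a_k=\lfloor2k/3\rfloor$,
\begin{equation}\label{eq:Fbound}
|F_{p^k}(u)|\le\N p^{a_k}\,\mathbf 1_{p^{a_k}\mid u}.
\end{equation}
\end{lemma}

\begin{proof}
The scaling rule follows from $G(tr,c)=\overline{\qr{t}{c}}G(r,c)$. For
coprime $c_1,c_2$, put $\epsilon=\qr{c_1}{c_2}\qr{c_2}{c_1}$. Then
$G(r,c_1c_2)=\bar\epsilon\,G(r,c_1)G(r,c_2)$. Factoring the sum
\eqref{eq:F} by the Chinese remainder theorem and using the scaling rule
gives a second factor $\bar\epsilon$. Since $\epsilon^2=1$ by quartic
reciprocity, $F_c(u)$ is multiplicative.

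For $c=p$ the sum in \eqref{eq:F} is $\chi_u(p)\overline{g(1,p)}^{\,2}/|p|$.
The classical identity $g(1,p)^2=-\qr{-1}{p}\alpha(p)\N p$
(see \cite[Lemma~3.1]{ji}) gives the value of $F_p$.

Write $P=\N p$, and suppose first that $4\nmid k$. Then $g(r^3,p^k)$
vanishes unless $k=3h+1$ and $r=p^hx$ with $p\nmid x$. In that case it is a
nontrivial character of $x\bmod p$ times a constant of modulus $P^{k-1/2}$.
Summing over $x\bmod p^{2h+1}$ shows that $F_{p^k}$ is supported on
$p^{2h}\Vert u$, where it has modulus $P^{2h}$.

If $4\mid k$, then
$g(r^3,p^k)=P^k\mathbf 1_{p^a\mid r}-P^{k-1}\mathbf 1_{p^{a'}\mid r}$ with
$a=\lceil k/3\rceil$ and $a'=\lceil(k-1)/3\rceil$. Hence
\[
|F_{p^k}(u)|=\bigl|P^{k-a}\mathbf 1_{p^{k-a}\mid u}
-P^{k-1-a'}\mathbf 1_{p^{k-a'}\mid u}\bigr|.
\]
As $k-a=a_k$ and $a-1\le a'\le a$, this gives \eqref{eq:Fbound}.
\end{proof}

\subsection{Quartic reflection}

We quote Kubota's functional equation in the following form. The general
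theory is in \cite[Chapter~II]{kp} and \cite{patterson}. The case of level
$4$ is written out in \cite[Section~4]{ddhl}.

\begin{lemma}\label{lem:kubota}
Let $\omega$ be unramified outside $S$ and of frequency $k\ne0$, and let
$\nu$ be coprime to $S$. Then $Z(s,\nu,\omega)$ is entire and of polynomial
growth in vertical strips, and
\[
Z(s,\nu,\omega)=\alpha(\nu)^k\,\N\nu^{1/2-s}
\sum_{i=1}^nA_i(s)\varphi_i(\nu)Z(1-s,\nu,\omega_i)\qquad(\Re s<1/2).
\]
The $\omega_i$ are Hecke characters of frequency $-k$, unramified outside
$S$. The $\varphi_i$ are periodic to a modulus composed of primes in $S$.
The $A_i$ are holomorphic in $\Re s<1/2$ and of polynomial growth in the
closed vertical strips there. All of these depend only on $\omega$ and $S$.
\end{lemma}

To see how this form arises, recall that $Z(s,\nu,\omega)/L_S(4s-1,\omega^4)$
is the part outside $S$ of a Fourier coefficient of an Eisenstein series on
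the fourfold cover of $\mathrm{SL}_2$. The constant term contains
$L_S(4s-2,\omega^4)/L_S(4s-1,\omega^4)$, and there is no residual pole
because $k\ne0$. One combines the functional equation of the Eisenstein
series with that of $L(4s-2,\omega^4)$. The terms $A_i\varphi_i$ collect the
local factors at $S$ and at infinity, whose poles lie among those of the
local factors of $L(3-4s,\bar\omega^4)$.

\begin{proof}[Proof of Proposition~\ref{prop:reflect}]
The character $\omega$ in \eqref{eq:omega} has frequency $k=\ell+1\ne0$, and
the sums over $b$ and $r$ in $I$ are finite. Move the contour to $\Re s=-3$,
apply Lemma~\ref{lem:kubota} with $\nu=r^3$, and replace $s$ by $1-s$. The
factor $X^{s-1/2}\N r^{3/2-3s}$ becomes
\[
(H^3/X)^{s-1/2}(\N r/H)^{3(s-1/2)}.
\]
The $i$th term therefore has the shape \eqref{eq:T}, with character
$\omega_i$, periodic function $\varphi(r)\varphi_i(r^3)$, parameters $j=3k$
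and $\kappa=3$, and $\Psi(s)=e^{(1-s)^2}A_i(1-s)$.
\end{proof}

\subsection{Poisson summation}

Let $\varrho_b(u)$ be $0$, $-1$ or $\N b-1$ according as $b\nmid u$,
$b\Vert u$ or $b^2\mid u$. Put
$\epsilon_b=\alpha(b)\overline{g(1,b)}/g(1,b)$ and
\[
F_{c,b}(u)=
\begin{cases}
\overline{\chi_u(b)}\,F_c(u),&b\nmid c,\\
\epsilon_b\,\varrho_b(u)F_{c/b}(u),&b\Vert c,\\
0,&b^2\mid c.
\end{cases}
\]
For a datum with parameter $j$ and a Hecke character $\psi$, define
\begin{gather*}
\beta_b(w)=\mathbf 1_{b\equiv1\ (m)}(\log\N b)\,\alpha(b)^j\,
V(\N b/Y)(\N b/Y)^{w-1/2},\\
\mathcal D_u(z,w;\psi)=\sum_b\beta_b(w)\sum_c\frac{\psi(c)F_{c,b}(u)}{\N c^z}.
\end{gather*}

\begin{lemma}\label{lem:poisson}
For each $\mathfrak d\in\{\mathfrak d_0,\dots,\mathfrak d_n\}$ there are
finitely many Hecke characters $\psi$, unramified outside $S$, and bounded
coefficients $\vartheta_\psi(u)$ such that
\begin{equation}\label{eq:poisson}
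\mathcal T_{\mathfrak d}(X)=\sum_\psi\sum_{u\ne0}
\frac{\vartheta_\psi(u)}{(2\pi i)^2\sqrt{UY}}\int_{(5/2)}\int_{(2)}
\Phi_{\mathfrak d}(z,w)X^{z-1/2}\Bigl(\frac U{\N u}\Bigr)^w
\mathcal D_u(z,w;\psi)\dd w\dd z.
\end{equation}
For $\mathfrak d_0$ the only character is $\psi=\eta$, and
$\vartheta_\eta=J$. For the other data every $\psi$ has frequency $2\ell+1$.
\end{lemma}

\begin{proof}
Expand $Z$ in \eqref{eq:T} and fix $s,b,c$. We first show that
\begin{equation}\label{eq:finite}
\begin{aligned}
&\sum_{r\bmod qbc}\varphi(r)\qr{r}{b}G(r,c)\,e\Bigl(-\frac{ru}{qbc}\Bigr)\\
&\qquad=g(1,b)\,|c|\,\overline{\alpha(c)}\,\overline{\qr{-q}{c}}\,
\varphi^\vee(uc^{-1})F_{c,b}(u),
\end{aligned}
\end{equation}
where $c^{-1}$ is the inverse modulo $q$. Since $b\equiv1\pmod{16q}$,
reciprocity gives $\qr{-1}{b}=\qr{q}{b}=1$ and $\qr{c}{b}=\qr{b}{c}$.

If $b\nmid c$, the Chinese remainder theorem splits the sum into the three
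factors
\[
\varphi^\vee(uc^{-1}),\qquad
\qr{c}{b}\overline{\chi_u(b)}\,g(1,b),\qquad
|c|\,\overline{\alpha(c)}\,\overline{\qr{-qb}{c}}F_c(u),
\]
and \eqref{eq:finite} follows. If $b^2\mid c$, every summand vanishes. If
$c=bc_1$ with $b\nmid c_1$, then
\[
\qr{r}{b}G(r,c)=\mathbf 1_{b\nmid r}\qr{b}{c_1}^2\,
\frac{\overline{g(1,b)}}{|b|}\,G(r,c_1).
\]
The sum modulo $b^2$ is $\N b\,\varrho_b(u)$. The sum modulo $c_1$ acquires
the factor $\qr{b}{c_1}^{-2}$ by scaling, which cancels the symbol above.
This proves \eqref{eq:finite} in all cases.

Next let $v\in C_c^\infty((0,\infty))$. The Fourier transform of
$\alpha(x)^jv(\N x)$ is given by
\[
\int_{\mathbb C}\alpha(x)^jv(\N x)e(x\xi)\dd x
=\frac{\alpha(\xi)^{-j}}{2\pi i}\int_{(2)}
\gamma_j(w)\widehat v(1-w)\N\xi^{-w}\dd w\qquad(\xi\ne0).
\]
This is the local functional equation at a complex place. We use it with
$v(x)=V(x)x^{\kappa(s-1/2)}$.

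Poisson summation expresses the sum over $r$ as $H/\N(qbc)$ times a sum over
$u\in\mathbb Z[i]$. Its terms are \eqref{eq:finite} multiplied by the
Fourier transform at $\xi=u\sqrt H/(qbc)$. The term $u=0$ vanishes: for
$\mathfrak d_0$ because $J(0)=0$, and for the other data because $j\ne0$.

The norm of $c$ now appears as $\N c^{-z}$ with $z=s+1/2-w$, and the scales
combine to
\[
(HY)^{-1/2}H^{1-w}Y^{w-1/2}X^{s-1/2}=(UY)^{-1/2}X^{z-1/2}U^w.
\]
Since $|F_{c,b}(u)|\le\N c$, everything converges absolutely. The remaining
coefficient is
\[
\alpha(u)^{-j}\,\omega(c)\alpha(c)^{j-1}\,
\overline{\qr{-q}{c}}\,\varphi^\vee(uc^{-1}).
\]
For $\mathfrak d_0$ it equals $J(u)\eta(c)$ by \eqref{eq:omega}. For the
other data, expand its last two factors in characters of $c\bmod m$. The
resulting characters $\psi$ have frequency $-(\ell+1)+3(\ell+1)-1=2\ell+1$.
\end{proof}

\section{Proof of the estimate for the nonprincipal contribution}

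\subsection{Zero density}

\begin{lemma}\label{lem:density}
The bound \eqref{eq:admissible} holds with $E(\sigma)=9/4-2\sigma$ for
$1/2<\sigma\le3/4$, and with $E(\sigma)=1-\sigma$ for $3/4<\sigma\le1$.
\end{lemma}

\begin{proof}
By (F) we may assume that $\eta$ has nonzero frequency. Since $A$ may depend
on $\varepsilon$ and the count is $O(U)$, we may also assume that $T$ is at
most an arbitrarily small fixed power of $U$. We write $\preceq$ for an
inequality up to such a power.

Let $\mathcal R$ be a set of fourth-power-free $u$ with $\N u\le U$. For
$|a(c)|\preceq1$ and $N\le U^2$ we claim that
\begin{equation}\label{eq:sieve}
\sum_{u\in\mathcal R}\Bigl|\sum_{\N c\le N}a(c)\chi_u(c)\Bigr|^2
\preceq N\Delta(N),
\end{equation}
where $\Delta$ is either of
\[
\Delta_1(N)=U+N+U^{3/4}N^{1/2}+U^{1/2}N^{3/4},\qquad
\Delta_2(N)=N+|\mathcal R|N^{1/2}.
\]

De Faveri's large sieve \cite[Theorem~1.1]{defaveri} bounds the left side by
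$(UN)^\varepsilon\Delta_1(N)\sum|a(c)|^2$ when $u$ and $c$ are both primary
and fourth-power-free. To deduce \eqref{eq:sieve}, fix the unit and the
power of $\lambda$ in $u$, write $c=c_0f^4$, and apply Minkowski's
inequality in $f$. The sum over $f$ converges like $\sum\N f^{-2}$.

For $\Delta_2$, note that $\chi_u\overline{\chi_{u'}}$ is nonprincipal and
of finite order when $u\ne u'$. So (F) gives
$\sum_c\chi_u\overline{\chi_{u'}}(c)e^{-\N c/N}\preceq N^{1/2}$. The Gram
matrix of the $\chi_u$ with $u\in\mathcal R$ therefore has row sums
$\preceq\Delta_2(N)$, and \eqref{eq:sieve} follows by duality.

Put $L_u(s)=L_S(s,\eta\chi_u)$. This function is entire and has conductor
$O(U)$. The approximate functional equation \cite[Theorem~5.3]{ik} and
\eqref{eq:sieve} give
\begin{equation}\label{eq:second}
\sum_{u\in\mathcal R}|L_u(\tfrac12+it)|^2\preceq\Delta(U^{1/2})
\qquad(|t|\preceq1).
\end{equation}

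We now apply the usual zero detection. Let $B\le C\le U$ be positive powers
of $U$. With $\mu$ the M\"obius function of $\mathbb Z[i]$, put
\[
R_u(s)=\sum_{\N c\le B}\frac{\mu(c)\eta\chi_u(c)}{\N c^s},\qquad
a(c)=\sum_{f\mid c,\ \N f\le B}\mu(f).
\]
If $L_u(\rho)=0$ with $\Re\rho\ge\sigma$ and $|\Im\rho|\le T$, then
\[
e^{-1/C}+\sum_{\N c>B}\frac{a(c)\eta\chi_u(c)}{\N c^\rho}e^{-\N c/C}
=\frac1{2\pi i}\int_{(1/2-\Re\rho)}\Gamma(s)C^s(L_uR_u)(\rho+s)\dd s.
\]
Thus either a dyadic block of the sum, of length $N$ with $B\le N\preceq C$,
is $\gg1/\log U$, or the integral is $\gg1$. Let $\mathcal R_1$ and
$\mathcal R_2$ be the corresponding sets of $u$.

For $\mathcal R_1$, remove the dependence on $\rho$ by the mean value
inequality on a disk of radius $1/\log U$, and use \eqref{eq:sieve}. For
$\mathcal R_2$, sum the integrals over $u$. We obtain
\[
|\mathcal R_1|\preceq\max_{B\le N\le C}N^{1-2\sigma}\Delta(N),\qquad
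|\mathcal R_2|\,C^{\sigma-1/2}\preceq
\max_{|t|\preceq1}\sum_{u\in\mathcal R_2}|(L_uR_u)(\tfrac12+it)|.
\]

If $\sigma\le3/4$, take $B=U^{1/2}$, $C=U$ and $\Delta=\Delta_1$. Then
$|\mathcal R_1|\preceq U^{9/4-2\sigma}$. By the Cauchy--Schwarz inequality,
\eqref{eq:sieve} and \eqref{eq:second}, we have
$|\mathcal R_2|\preceq U^{3/2-\sigma}\le U^{9/4-2\sigma}$.

If $\sigma>3/4$, take $B=U^\delta$, $C=U^{1/2}$ and $\Delta=\Delta_2$, where
$0<\delta<(\sigma-3/4)/2$. Use $R_u\ll B^{1/2}$ on the critical line. Then
\[
|\mathcal R_1|\preceq U^{1-\sigma}+|\mathcal R_1|B^{3/2-2\sigma},\qquad
|\mathcal R_2|\preceq BU^{1-\sigma}+|\mathcal R_2|BU^{3/4-\sigma}.
\]
In both inequalities the last term is absorbed into the left side. Since
$\delta$ can be taken arbitrarily small, the lemma follows.
\end{proof}

\subsection{Moving the contours}

Write each $u\ne0$ as $u=u_0d^4$ with $u_0$ fourth-power-free and
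$d\in\mathbb Z[i]$ determined up to units. Put
$\Lambda(\sigma)=7\max(0,1-\frac32\sigma)$.

\begin{lemma}\label{lem:euler}
We have
\[
\sum_c\frac{\psi(c)F_c(u)}{\N c^z}=\frac{P_u(z)}{L_S(z,\psi\chi_{u_0})},
\]
where $P_u$ is holomorphic in $\Re z>0$. Let $\Re z\ge\sigma\ge1/2$ and let
$\Re w$ be bounded. Then
$P_u(z)\ll\N u^\varepsilon\N d^{\Lambda(\sigma)}$, and
\begin{equation}\label{eq:Du}
L_S(z,\psi\chi_{u_0})\mathcal D_u(z,w;\psi)
=P_u(z)\sum_b\beta_b(w)\overline{\chi_u(b)}
+O\bigl(Y^{1/2}\N u^\varepsilon\N d^{\Lambda(\sigma)}\bigr).
\end{equation}
The left side is holomorphic in $\Re z>0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:F}, the Euler factor at $p\nmid u$ is
$1-\psi\chi_{u_0}(p)\N p^{-z}$. Hence $P_u$ is a product over $p\mid u$.

Suppose that $p^v\Vert u$ with $v\ge1$. Apart from its constant term, the
Euler factor has $O(v)$ terms, indexed by $k\ge4$ with $a_k\le v$. Each is
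at most $\N p^{a_k-k\sigma}\le\N p^{a_k(1-3\sigma/2)}$. If $v\le3$, only
$k=4$ occurs, and that term is at most $\N p^{2-4\sigma}\le1$. If $v\ge4$,
then $v$ is at most $7$ times the exponent of $p$ in $d$. The divisor bound
now gives the estimate for $P_u$.

In $\mathcal D_u$ only the Euler factor at $b$ changes. For $b\nmid u$ the
series over $c$ is multiplied by
\[
\overline{\chi_u(b)}\bigl(1-\psi\chi_u(b)\N b^{-z}\bigr)^{-1}
=\overline{\chi_u(b)}+O(Y^{-1/2}).
\]
For $b\mid u$ the factor at $b$ is replaced by
$\epsilon_b\varrho_b(u)\psi(b)\N b^{-z}\ll Y^{1/2}$. Summing over $b$ gives
\eqref{eq:Du}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:np}]
Choose a small $\Delta>0$, then a much smaller $\tau>0$, and put $T=X^\tau$.
Losses of the form $X^{O(\Delta)}T^{O_\Delta(1)}$ are absorbed into
$X^\varepsilon$. We start from \eqref{eq:poisson}.

Let $\delta_u=1$ if the datum is $\mathfrak d_0$ and $u=f^4$ for some $f$,
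and let $\delta_u=0$ otherwise. By \eqref{eq:Q} and \eqref{eq:Ipr},
subtracting $I_{\rm pr}$ from $I$ amounts to replacing $\mathcal D_u$ by
\[
\mathcal D_u^*=\mathcal D_u-\delta_u\frac{Y\widehat V(w+\frac12)}{h_m}\,
\frac{P_u(z)}{L_S(z,\psi\chi_{u_0})}.
\]
So in all cases we must estimate \eqref{eq:poisson} with $\mathcal D_u^*$ in
place of $\mathcal D_u$. Moving $w$ far to the right shows that the terms
with $\N u>UT$ are negligible.

Consider the functions $L_S(s,\psi\chi_{u_0})$ for the characters $\psi$ in
\eqref{eq:poisson}. When $j\ne0$, consider also
$L_S(s,\alpha^{-j}\xi\chi_{u_0})$ for all characters $\xi$ modulo $m$.
Assign to $u_0$ the largest $\sigma\in\frac12+\Delta\mathbb Z_{\ge0}$ for
which one of these functions has a zero in $\Re s\ge\sigma$, $|\Im s|\le3T$.
If there is no such zero, assign $\sigma=1/2$. Thus $\sigma\le\Theta$.

The Borel--Carath\'eodory and three-circles theorems give, as in
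\cite[Lemma~4.2]{ji},
\begin{equation}\label{eq:recip}
L_S(z,\psi\chi_{u_0})^{-1}\ll X^\varepsilon
\qquad(\Re z\ge\sigma+2\Delta,\ |\Im z|\le T).
\end{equation}

To estimate the sum over $b$, detect $b\equiv1\pmod m$ by characters and
apply the explicit formula. For $|\Im w|\le T$ and bounded $\Re w$, the
zeros above height $3T$ contribute a negligible amount, and we find
\begin{equation}\label{eq:bsum}
\sum_b\beta_b(w)\overline{\chi_u(b)}=
\begin{cases}
\delta_uh_m^{-1}Y\widehat V(w+\frac12)+O(X^\varepsilon Y^{1/2}),&j=0,\\
O(X^\varepsilon Y^\sigma),&j\ne0.
\end{cases}
\end{equation}
The first case uses (F). In that case only primary $u$ coprime to $S$ occur,
and $\chi_u$ is ramified at every prime dividing $u_0$, so a pole arises
exactly when $u=f^4$. In the second case the characters have nonzero
frequency, so there is no pole.

For each $u$, move $w$ to $\Re w=1-\sigma+\Delta$ and truncate both
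integrals at height $T$. Then move $z$ to $\Re z=\sigma+2\Delta$. These
contours stay in the domain of $\Phi_{\mathfrak d}$, whose rapid decay makes
the tails and the horizontal segments negligible. Put $X_*=X$ if $j=0$ and
$X_*=XY$ otherwise. By \eqref{eq:Du}, \eqref{eq:recip} and \eqref{eq:bsum},
the term indexed by $u$ is
\begin{equation}\label{eq:term}
\ll X^\varepsilon U^{-1/2}X_*^{\sigma-1/2}
(U/\N u)^{1-\sigma}\,\N d^{\Lambda(\sigma)}.
\end{equation}

Put $E^*=E(\sigma)$ for $\sigma\le3/4$ and $E^*=1/4$ for $\sigma>3/4$. For
$1\le U_1\le UT$, the number of $u_0$ of norm at most $U_1$ assigned to
$\sigma$ is $O(X^\varepsilon U_1^{E^*})$. For $\sigma=1/2$ this holds
because $E(1/2)\ge1$. For larger $\sigma$ it follows from admissibility or
from Lemma~\ref{lem:density}.

The assumption $E(\sigma)\ge5/2-3\sigma$ implies
\[
E^*\ge1-\sigma,\qquad 4E^*\ge1+\Lambda(\sigma).
\]
By the first inequality, the sum of \eqref{eq:term} over the $u$ assigned to
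$\sigma$ is
\[
\ll X^\varepsilon U^{-1/2}X_*^{\sigma-1/2}
\sum_{\N d^4\le UT}\N d^{\Lambda(\sigma)}\Bigl(\frac U{\N d^4}\Bigr)^{E^*}.
\]
By the second, this is $O(X^\varepsilon U^{E^*-1/2}X_*^{\sigma-1/2})$. The
values $\sigma\le3/4$ contribute $\mathcal N(X_*,U)$, and the remaining ones
contribute $U^{-1/4}X_*^{\Theta-1/2}$. This proves \eqref{eq:np1} and
\eqref{eq:np2}.
\end{proof}

\section{Derivation of the main term}

\begin{lemma}\label{lem:Q}
The function $\mathcal Q(z,w)$ is holomorphic, bounded and nonzero for
$\Re z>3/4$, $\Re w\ge1/8$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:F}, the left side of \eqref{eq:Q} is an Euler product. Put
$x=\eta(p)\N p^{-z}$ and $y=\N p^{-4w}$. The factor of $\mathcal Q$ at $p$
is
\[
1+\frac1{1-x}\Bigl(xy+(1-y)\sum_{h\ge1}y^h\sum_{k\ge4}F_{p^k}(p^{4h})x^k\Bigr).
\]
In the stated region $|x|\le\N p^{-3/4}$ and $|y|\le\N p^{-1/2}$.

The indices $k$ with $4\le k<12$ that can occur are $4,7,8,10$, and each
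satisfies $a_k-3k/4\le-1$. For $k\ge12$ we have $a_k-3k/4\le-k/12$. By
\eqref{eq:Fbound}, the sum over $k$ is therefore $O(\N p^{-1})$. The factor
at $p$ is $1+O(\N p^{-5/4})$ with an absolute constant. So the product
converges absolutely and uniformly. No factor vanishes, because $S$ contains
all primes of small norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pr}]
The function $1/L_S(z,\eta)$ is holomorphic and of polynomial growth in
$\Re z\ge\Theta+\varepsilon$. In \eqref{eq:Ipr}, move $z$ to
$\Re z=\Theta+\varepsilon$ and then $w$ to $\Re w=1/4-\delta_0$. Throughout,
$\Re(z+w)>1$ and $\Re w\ge1/8$. The integral on the new lines gives the
error term.

The only pole crossed is that of $\zeta_S(4w)$ at $w=1/4$. By
\eqref{eq:Phi}, its residue gives the main term, with
\[
K=\frac{\gamma_0(1/4)\,\widehat V(3/4)^2}{4h_m\,\N q^{3/4}}
\operatorname*{Res}_{s=1}\zeta_S(s)>0.\qedhere
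\]
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
Let $E$ be the admissible exponent in (i) or (ii). In both cases
$E(\sigma)\ge5/2-3\sigma$. Suppose that the conclusion fails, so that in
particular $\Theta>3/4$. For $0<t<1/6$ and $y>0$, take $H=X^{2/3-t}$ and
$Y=X^y$. The scales on the two sides of Proposition~\ref{prop:reflect} are
then
\[
U=X^{1/3+t+y},\qquad X'=H^3/X=X^{1-3t},\qquad U'=X'Y/H=X^{1/3-2t+y}.
\]

Put $\mathcal M=U^{-1/4}Y^{1/2}X^{\Theta-1/2}$. Combine the three
propositions, applying \eqref{eq:np2} with $X'$ in place of $X$. For every
$\eta$ of positive frequency we obtain
\begin{equation}\label{eq:compare}
\frac{M_\eta(X)}{X^{\Theta+\varepsilon}}\ll
U^{-\delta_0}+Y^{-1/2}+X^{-3t(\Theta-3/4)}Y^{\Theta-1}
+\frac{\mathcal N(X,U)+\mathcal N(X'Y,U')}{\mathcal M}.
\end{equation}
The first three terms are negative powers of $X$. We now choose $t$ and $y$
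so that the last one is as well.

In case (i) we have $\Theta>\theta$. At $t=y=0$ we have $U=U'=X^{1/3}$ and
$X'=X$. Both values of $\mathcal N$ then equal
$U^{-1/4}X^{\theta-1/2}=X^{\theta-\Theta}\mathcal M$. The exponents are
continuous in $t$ and $y$, so any sufficiently small $t=y>0$ will do.

In case (ii) we have $\Theta>13/16$. Take $t=1/24$ and $y=1/8$, so that
$U=X^{1/2}$, $U'=X^{3/8}$ and $X'Y=X$. Here
$\mathcal N(X,U)=\max(U^{1/2},X^{1/4})$. Both values of $\mathcal N$
therefore equal $X^{1/4}$, while $\mathcal M=X^{\Theta-9/16}$. The last term
of \eqref{eq:compare} is $O(X^{13/16-\Theta})$.

In either case $M_\eta(X)\ll_\eta X^{\Theta-\delta}$ for $X\ge1$, where
$0<\delta<\Theta-3/4$ and $\delta$ does not depend on $\eta$. Moving the
contour in \eqref{eq:M} to the right shows that $M_\eta(X)$ decreases
rapidly as $X\to0$. By Mellin inversion,
\[
e^{(z-1/4)^2}\frac{L_S(4z-2,\omega^4)\,\mathcal Q(z,1/4)}{L_S(z,\eta)}
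=\int_0^\infty M_\eta(X)X^{-z-1}\dd X,
\]
and the right side is holomorphic in $\Re z>\Theta-\delta$. In that
half-plane $L_S(4z-2,\omega^4)$ is an absolutely convergent Euler product,
and $\mathcal Q(z,1/4)\ne0$ by Lemma~\ref{lem:Q}. Hence $L(z,\eta)\ne0$ for
$\Re z>\Theta-\delta$.

The same holds for negative frequencies by complex conjugation, and for
frequency zero by (F). This contradicts the definition of $\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:density}, the exponent $9/4-2\sigma$ is admissible. For
$\sigma\le3/4$ it is at most $3-3\sigma=\frac14+3(\frac{11}{12}-\sigma)$. So
Theorem~\ref{thm:transfer}(i) applies with $\theta=11/12$.
\end{proof}

\section{AI statement}
This paper was produced by an AI model and has not been checked by a human.

\end{document}
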